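\documentclass{amsproc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\nd}{\mathrm{d}}
\newcommand{\vep}{\varepsilon}
\newcommand{\CL}{\mathcal{L}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Spectral Form Factor and Weyl's Law]{Spectral Form Factor and Remainder in Weyl's Law on the Modular Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the spectral form factor of the modular surface at height $T$ for times between $2\log T$ and $(12/5-\vep)\log T$, which lie beyond the diagonal range. We show unconditionally that it has the Poisson order of magnitude predicted by Bogomolny, Leyvraz, and Schmit. It follows that the remainder in Weyl's law has mean square $\gg T/\log T$, the expected order, and that it is $\Omega_{\pm}(\sqrt{T/\log T})$.
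\end{abstract}

\maketitle

\section{Introduction}

Let $\varGamma=\mathrm{PSL}_2(\BZ)$. Write the Laplace eigenvalues of the Maass cusp forms on $\varGamma\backslash\BH^2$ as $1/4+t_j^2$, with $0<t_1\leqslant t_2\leqslant\cdots$. Weyl's law takes the form
\begin{align}\label{1eq: Weyl}
\#\{j: t_j\leqslant t\}=M(t)+R(t),\qquad M(t)=\frac{t^2}{12}-\frac{2t}{\pi}\log t+\frac{2+\log(\pi/2)}{\pi}\,t,
\end{align}
where $R(t)=O(t/\log t)$. Selberg observed that on an arithmetic surface the large multiplicities of the lengths of closed geodesics force the remainder to be large. His argument gives
\begin{align}\label{1eq: Selberg}
\frac1T\int_T^{2T}R(t)^2\,\nd t\gg\frac{T}{\log^2T};
\end{align}
see \cite{Hejhal-1,Sarnak}.

In 1992, the computations in \cite{BGGS,BSS} indicated that the $t_j$ behave locally like a Poisson process, although random matrix statistics are expected for a generic hyperbolic surface. The form factor distinguishes the two. Fix a real $g\in C_c^\infty(\BR)$ and a non-negative $w\in C_c^\infty(1,2)$, neither identically zero. Put $\widehat g(t)=\int g(u)e^{itu}\,\nd u$ and
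\begin{align}\label{1eq: K}
K(U,T)=\frac{\displaystyle\int w\Big(\frac\tau T\Big)\Big|\sum_j\widehat g(t_j-\tau)e^{iUt_j}\Big|^2\nd\tau}{\displaystyle\int w\Big(\frac\tau T\Big)\sum_j|\widehat g(t_j-\tau)|^2\,\nd\tau}.
\end{align}
At times $U\asymp\log T$, Poisson statistics mean that $K\approx1$, whereas random matrix statistics would give $K\asymp U/T$.

If $U\to\infty$ and $e^{U/2}=o(T)$, then only the diagonal terms on the geometric side of the trace formula matter, and $K\asymp e^{U/2}/T$. This exponential growth underlies \eqref{1eq: Selberg} and the work of Luo and Sarnak \cite{Luo-Sarnak} on the number variance. Rudnick \cite{Rudnick} proved a central limit theorem for times $o(\log T)$.

In 1996, Bogomolny, Leyvraz, and Schmit \cite{BLS} treated the off-diagonal terms by a heuristic of Hardy--Littlewood type. They predicted that the growth stops at $U=2\log T$ and that the form factor then stays on the Poisson plateau. Their formula for the correlations of the multiplicities was proved, for each fixed shift, by Peter \cite{Peter}. The mean square of $R(t)$ is formally proportional to $T\int K(U,T)U^{-2}\nd U$, so on this prediction its true order is $T/\log T$.

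In 2004, Li and Sarnak \cite{Li-Sarnak} improved \eqref{1eq: Selberg} to
\begin{align}\label{1eq: Li-Sarnak}
\frac1T\int_T^{2T}R(t)^2\,\nd t\gg\frac{T}{\log^2T}\exp\big((\log\log T)^{\vartheta}\big),
\end{align}
for a constant $0<\vartheta<1$, by means of the lower bounds of Fouvry and Michel \cite{FM} for Kloosterman sums. As far as we know, this has remained the record. It misses the predicted order by a factor $(\log T)^{1-o(1)}$.

We prove that the plateau exists up to constant factors, and we obtain the predicted order in \eqref{1eq: Li-Sarnak}. Let $S(m,n;c)$ be the Kloosterman sum, and for $y>0$ set
\begin{align}\label{1eq: kappa}
\kappa(y)=\frac{12}{\pi^2\|g\|_2^2}\sum_{\substack{a,c\geqslant1\\(a,c)=1}}\frac{S(a,a;c)^2\varrho(c)^2}{a^2c^2}\,g\Big(2\log\frac{c}{ay}\Big)^2,\qquad
\varrho(c)=\prod_{p\mid c}\Big(1-\frac1{p^2}\Big)^{-1}.
\end{align}

\begin{thm}\label{thm: form factor}
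Fix $\vep>0$ and let $T\to\infty$. Uniformly for
\begin{align}\label{1eq: range}
2\log T\leqslant U\leqslant(12/5-\vep)\log T,
\end{align}
we have
\begin{align}\label{1eq: asymptotic}
K(U,T)=\bigg(\int xw(x)\,\nd x\bigg)^{-1}\int xw(x)\,\kappa\Big(\frac{\pi e^{U/2}}{xT}\Big)\nd x+o(1),
\end{align}
and
\begin{align}\label{1eq: plateau}
K(U,T)\asymp_{g,w}1.
\end{align}
\end{thm}

\begin{remark}
We do not prove the exact value $K=1+o(1)$ of the plateau. By \eqref{1eq: asymptotic}, this is now a question about the second moment of Kloosterman sums over the modulus. In Appendix \ref{app: local} we check that $\kappa(y)$ tends to $1$ if $S(a,a;c)^2$ is replaced by its mean over $a$.
\end{remark}

\begin{thm}\label{thm: Weyl}
For all large $T$,
\begin{align}\label{1eq: mean square}
\frac1T\int_T^{2T}R(t)^2\,\nd t\gg\frac{T}{\log T},
\end{align}
and, for either choice of sign,
\begin{align}\label{1eq: Omega}
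\sup_{T\leqslant t\leqslant2T}\pm R(t)\gg\sqrt{\frac{T}{\log T}}.
\end{align}
Moreover, for fixed $0<\eta\leqslant1$ and $\eta/\log T\leqslant\varDelta\leqslant1$, the number variance satisfies
\begin{align}\label{1eq: number variance}
\frac1T\int_T^{2T}\big(R(t+\varDelta)-R(t)\big)^2\nd t\gg_\eta\frac{T}{\log T}.
\end{align}
\end{thm}

Thus, in windows of length $\varDelta\asymp1/\log T$, the variance of the number of eigenvalues is at least a constant multiple of its mean.

Both theorems rest on two propositions. Call $G\in C_c^\infty(\BR)$, which may depend on $T$, \emph{$\eta$-admissible} if $G^{(k)}\ll_k1$ for all $k\geqslant0$ and
\begin{align}\label{1eq: support}
\operatorname{supp}G\subset\big[\tfrac32\log T,\ (\tfrac{12}5-\eta)\log T\big].
\end{align}
For such $G$ put
\begin{align}\label{1eq: Z}
Z_G(\tau)=\sum_j\widehat G(t_j-\tau).
\end{align}

\begin{prop}\label{prop: main}
Fix $0<\eta\leqslant1/5$. If $G$ is $\eta$-admissible, then
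\begin{align}\label{1eq: main}
\begin{aligned}
&\int w\Big(\frac\tau T\Big)|Z_G(\tau)|^2\nd\tau\\
&\quad=\frac4\pi\sum_{\substack{a,c\geqslant1\\(a,c)=1}}\frac{S(a,a;c)^2\varrho(c)^2}{a^2c^2}\int\tau w\Big(\frac\tau T\Big)\Big|G\Big(2\log\frac{c\tau}{\pi a}\Big)\Big|^2\nd\tau+O\big(T^{2-\eta/4}\big).
\end{aligned}
\end{align}
\end{prop}

\begin{prop}\label{prop: Kloosterman}
Uniformly for integers $a\geqslant1$ and real $x>0$,
\begin{align}\label{1eq: upper}
\sum_{\substack{c\leqslant x\\(c,a)=1}}\frac{S(a,a;c)^2}{c}\ll x.
\end{align}
For fixed $0<\eta\leqslant1$ and all large $x$,
\begin{align}\label{1eq: lower}
\sum_{x<c\leqslant(1+\eta)x}\frac{S(1,1;c)^2}{c}\gg_\eta x.
\end{align}
\end{prop}

For Proposition \ref{prop: main}, we write the geometric side of the trace formula in terms of Zagier $L$-series, as in Soundararajan and Young \cite{SY}. Heath-Brown's fourth moment bound, a consequence of his quadratic large sieve \cite{HB}, allows us to cut these series off just below length $T$. Poisson summation then turns a Dirichlet polynomial longer than $T$ into a sum over fractions $a/c$ whose mean square is dominated by its diagonal. The link between this problem and squares of Kloosterman sums goes back to \cite{BLS,Li-Sarnak}.

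In Proposition \ref{prop: Kloosterman}, the method of Fouvry and Michel \cite{FM} loses a power of $\log\log x$ in \eqref{1eq: upper} (see also \cite{KS}) and a factor $(\log x)^{1-o(1)}$ in \eqref{1eq: lower}. Our upper bound follows the argument of Shiu \cite{Shiu}; the first absolute moment was recently treated in a similar spirit in \cite{Log}. For the lower bound we use Michel's idea \cite{Michel,FM} of keeping a few large prime factors away from the small values of Kloosterman sums by the vertical Sato--Tate law. The new point is that the factor coming from the small primes is never bounded from below. It is kept as a weight, and the small values at the large primes are shown to be rare with respect to this weight.

\subsection*{Notation}

The symbols $\ll$, $\gg$, $\asymp$, and $O$ have their usual meanings. Implied constants may depend on $\vep$, $A$, $\eta$, the fixed test functions, and the constants in $G^{(k)}\ll_k1$. In error terms, $\vep>0$ is arbitrarily small and $A$ is arbitrarily large. We write $e(x)=e^{2\pi ix}$ and $d(n)$ for the divisor function. The letter $p$ denotes a prime, and a bar denotes the inverse to the relevant modulus.

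\section{Preliminaries}

\subsection{Kloosterman Sums}

For $(a,c)=1$ put
\begin{align*}
f(a;c)=\frac{S(a,a;c)^2}{c},\qquad m(c)=\frac1{\varphi(c)}\sum_{a\in(\BZ/c\BZ)^\times}f(a;c).
\end{align*}
The Weil bound and twisted multiplicativity (see \cite{IK}) give
\begin{align}\label{2eq: Weil}
0\leqslant f(a;c)\leqslant d(c)^2,\qquad f(a;c_1c_2)=f(a\overline{c_2};c_1)f(a\overline{c_1};c_2)\quad\text{if }(c_1,c_2)=1.
\end{align}
In particular, $m$ is multiplicative and $m(p^k)\leqslant(k+1)^2$.

For odd $p$, the congruence $y+\overline y\equiv z+\overline z\pmod p$ has $2(p-2)$ solutions, namely $z\equiv y^{\pm1}$. Hence the sum of $S(a,a;p)^2$ over all $a$ modulo $p$ is $2p(p-2)$. Removing the term $a=0$, we get
\begin{align}\label{2eq: m(p)}
m(p)=\frac{p^2-2p-1}{p(p-1)}\quad(p>2),\qquad m(2)=\frac12.
\end{align}
So $0<m(p)<1$ and $m(p)=1+O(1/p)$. Comparison of the Dirichlet series with $\zeta(s)$ shows that, for $z\geqslant2$,
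\begin{align}\label{2eq: sum of m}
\sum_{q\leqslant z}\frac{m(q)}q\asymp\sum_{q\leqslant z}\frac{\mu^2(q)m(q)}q\asymp\log z.
\end{align}

\begin{lem}\label{lem: Katz}
Let $\delta>0$, and let $p$ be large in terms of $\delta$. Then $f(a;p)\leqslant\delta^2$ for at most $2\delta(p-1)$ of the classes $a\in(\BZ/p\BZ)^\times$.
\end{lem}

\begin{proof}
By the theorem of Katz \cite{Katz}, as $p\to\infty$ the numbers $S(b,1;p)/\sqrt p$, with $b\in(\BZ/p\BZ)^\times$, become equidistributed in $[-2,2]$ for the density $\sqrt{4-x^2}/2\pi$. The proportion of them in $[-\delta,\delta]$ is therefore at most $2\delta/\pi+o(1)$. Now use $S(a,a;p)=S(a^2,1;p)$ and the fact that $a\mapsto a^2$ is two-to-one.
\end{proof}

\subsection{Zagier $L$-Series}

For $n\geqslant3$ let $\rho_q(n)$ be the number of $x$ modulo $2q$ with $x^2\equiv n^2-4\pmod{4q}$. Define
\begin{align}\label{2eq: Zagier}
L_n(s)=\frac{\zeta(2s)}{\zeta(s)}\sum_{q\geqslant1}\frac{\rho_q(n)}{q^s}=\sum_{q\geqslant1}\frac{\lambda_q(n)}{q^s},\qquad \mathrm{Re}(s)>1.
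\end{align}
Write $n^2-4=Dl^2$, with $D>1$ a fundamental discriminant. By \cite[Proposition 3]{Zagier},
\begin{align}\label{2eq: factor}
L_n(s)=L(s,\chi_D)\sum_{k\mid l}\frac{\mu(k)\chi_D(k)}{k^s}\,\sigma_{1-2s}(l/k).
\end{align}
Thus $L_n(s)$ is entire, and the finite sum is $O(n^\vep)$ for $\mathrm{Re}(s)\geqslant1/2$. We set
\begin{align*}
\beta(n)=L_n(1),
\end{align*}
so that $\beta(n)\ll n^\vep$.

The substitution $x=2y-n$ shows that $\rho_q(n)$ counts the solutions of $y+\overline y\equiv n\pmod q$. Therefore
\begin{align}\label{2eq: rho}
\rho_q(n)=\frac1q\sum_{h\,(\mathrm{mod}\,q)}S(h,h;q)\,e\Big(\frac{hn}q\Big).
\end{align}

\subsection{The Fourth Moment Bound of Heath-Brown}

The following is contained in \cite[Theorem 2]{HB}.

\begin{lem}\label{lem: HB}
For $Y\geqslant1$ and real $t$, with $D$ running over fundamental discriminants,
\begin{align*}
\sum_{1<D\leqslant Y}|L(1/2+it,\chi_D)|^4\ll\big(Y(1+|t|)\big)^{1+\vep}.
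\end{align*}
\end{lem}

\begin{cor}\label{cor: HB}
We have
\begin{align*}
\sum_{3\leqslant n\leqslant N}|L_n(1/2+it)|^2\ll N^{3/2+\vep}(1+|t|).
\end{align*}
\end{cor}

\begin{proof}
If $n^2-4=Dl^2$, then $(n+l\sqrt D)/2$ is a unit of $\BQ(\sqrt D)$ lying in $(1,n)$. So each $D\leqslant N^2$ arises from $O(\log N)$ values of $n\leqslant N$. By \eqref{2eq: factor} and Lemma \ref{lem: HB}, the sum of $|L_n(1/2+it)|^4$ is $O(N^{2+\vep}(1+|t|)^2)$. Apply Cauchy--Schwarz.
\end{proof}

\subsection{The Selberg Trace Formula}

Let
\begin{align}\label{2eq: un}
u_n=2\log\frac{n+\sqrt{n^2-4}}2=2\log n+O(n^{-2})
\end{align}
be the length of the closed geodesics of trace $n$. We quote the trace formula for $\varGamma$ from \cite[Chapter 11]{Hejhal-2}, with the hyperbolic classes collected by trace as in \cite[\S2]{SY}.

\begin{lem}\label{lem: trace}
Let $\phi\in C_c^\infty(\BR)$ be even and let $h=\widehat\phi$. Then
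\begin{align*}
h(i/2)+\sum_jh(t_j)=\int_0^\infty h(t)\omega(t)\,\nd t+2\sum_{n\geqslant3}\beta(n)\phi(u_n)+2\sum_{n\geqslant2}\frac{\Lambda(n)}n\phi(2\log n),
\end{align*}
where, with $\psi=\Gamma'/\Gamma$,
\begin{align*}
\omega(t)={}&\frac{t\tanh\pi t}6+\frac1\pi\log\frac\pi2-\frac1\pi\mathrm{Re}\big(\psi(\tfrac12+it)+\psi(1+it)\big)\\
&+\frac1{\cosh\pi t}\Big(\frac14+\frac{2\cosh(\pi t/3)}{3\sqrt3}\Big).
\end{align*}
\end{lem}

We shall only use that $\omega$ is continuous on $[0,\infty)$ and that
\begin{align}\label{2eq: omega}
\omega(t)=M'(t)+O(1/t),\qquad t\geqslant1.
\end{align}

\subsection{Two Results from Sieve Theory}

\begin{lem}\label{lem: sieve}
Let $F\geqslant0$ be a function on $(\BZ/q\BZ)^\times$ with mean value $\langle F\rangle$. If $2\leqslant y\leqslant(Y/q)^{1/3}$, then
\begin{align*}
\sum_{\substack{n\leqslant Y,\ (n,q)=1\\ p\mid n\,\Rightarrow\,p>y}}F(n)\ll\langle F\rangle\frac{Y}{\log y},
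\end{align*}
with an absolute implied constant.
\end{lem}

\begin{proof}
By Selberg's sieve (see \cite[Lemma 2]{Shiu}), each reduced class modulo $q$ contains $O\big(Y/(\varphi(q)\log y)+y^2\big)$ of the integers in question. The second term is dominated by the first.
\end{proof}

We also need the Bombieri--Vinogradov theorem \cite[Chapter 17]{IK}, in the form
\begin{align}\label{2eq: BV}
\sum_{q\leqslant Y^{1/3}}E(Y;q)\ll\frac{Y}{\log^3Y},\qquad E(Y;q)=\max_{2\leqslant y\leqslant Y}\max_{(b,q)=1}\Big|\pi(y;q,b)-\frac{\mathrm{li}(y)}{\varphi(q)}\Big|.
\end{align}

\section{Initial Reductions}\label{sec: reductions}

In \S\S\ref{sec: reductions}--\ref{sec: proof main}, $G$ is $\eta$-admissible, $T\leqslant\tau\leqslant2T$, and
\begin{align}\label{3eq: N, Q}
N=T^{6/5-\eta/2},\qquad Q=T^{1-\eta/2}.
\end{align}
As $\eta\leqslant1/5$, we have $T^{9/10}\leqslant Q\leqslant T\leqslant N$.

\subsection{Application of Selberg}

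Integration by parts gives
\begin{align}\label{3eq: decay}
\widehat G(t)\ll T^{3|\mathrm{Im}(t)|}(1+|t|)^{-A}\log T.
\end{align}
Since $G$ vanishes near $0$, we have $\int\widehat G(t)\nd t=\int t\,\widehat G(t)\nd t=0$. For $|t-\tau|\leqslant T/2$, the function $M'(t)$ differs from a linear function of $t$ by $O((t-\tau)^2/T^2)$. Hence
\begin{align}\label{3eq: smooth part}
\int_0^\infty\widehat G(t-\tau)M'(t)\,\nd t\ll1.
\end{align}

Apply Lemma \ref{lem: trace} with
\begin{align*}
\phi(u)=G(u)e^{-i\tau u}+G(-u)e^{i\tau u},\qquad h(t)=\widehat G(t-\tau)+\widehat G(-t-\tau).
\end{align*}
By \eqref{3eq: decay}, the left-hand side is $Z_G(\tau)+O(1)$. The integral is $O(1)$ by \eqref{2eq: omega} and \eqref{3eq: smooth part}, and the sum over prime powers is $O(\log T)$. In the hyperbolic sum $n\gg T^{3/4}$, so by \eqref{2eq: un} we may replace $u_n$ by $2\log n$ at a cost
\begin{align*}
\ll\sum_{n\gg T^{3/4}}Tn^{-2+\vep}\ll T^{1/4+\vep}.
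\end{align*}
We conclude that
\begin{align}\label{3eq: geometric}
Z_G(\tau)=2\sum_n\beta(n)G(2\log n)n^{-2i\tau}+O(T^{1/4+\vep}).
\end{align}
The sum is supported on $T^{3/4}\leqslant n\leqslant N$.

\subsection{Truncation of the $L$-Series}

Fix a smooth function $v$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Its Mellin transform $\widetilde v(z)$ decays rapidly in vertical strips and is holomorphic apart from a simple pole of residue $1$ at $z=0$. Define
\begin{align}\label{3eq: beta Q}
\beta_Q(n)=\sum_q\frac{\lambda_q(n)}q\,v\Big(\frac qQ\Big),\qquad B(\tau)=\sum_n\beta_Q(n)G(2\log n)n^{-2i\tau}.
\end{align}

\begin{lem}\label{lem: truncation}
We have
\begin{align*}
\int_T^{2T}|Z_G(\tau)-2B(\tau)|^2\nd\tau\ll T^{2-3\eta/4+\vep}.
\end{align*}
\end{lem}

\begin{proof}
By Mellin inversion and a shift of the contour,
\begin{align*}
\beta_Q(n)-\beta(n)=\frac1{2\pi i}\int_{(-1/2)}L_n(1+z)\,\widetilde v(z)Q^z\,\nd z.
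\end{align*}
Cauchy--Schwarz and Corollary \ref{cor: HB} give
\begin{align*}
\sum_{3\leqslant n\leqslant N}|\beta_Q(n)-\beta(n)|^2\ll N^{3/2+\vep}/Q.
\end{align*}
By \eqref{3eq: geometric} and the mean value theorem for Dirichlet polynomials \cite[Theorem 9.1]{IK}, the integral in the lemma is
\begin{align*}
\ll(T+N)N^{3/2+\vep}/Q+T^{3/2+\vep}.
\end{align*}
Finally, $N^{5/2}/Q=T^{2-3\eta/4}$ by \eqref{3eq: N, Q}.
\end{proof}

\section{Application of Poisson}

\subsection{Formula for the Fourier Coefficients}

\begin{lem}\label{lem: Fourier}
We have
\begin{align}\label{4eq: Fourier}
\beta_Q(n)=\sum_{c\geqslant1}\frac{V(c)}{c^2}\sum_{a\in(\BZ/c\BZ)^\times}S(a,a;c)\,e\Big(\frac{an}c\Big),
\end{align}
where $V(c)$ is real and bounded, vanishes for $c>2Q$, and satisfies
\begin{align}\label{4eq: V}
V(c)=\varrho(c)+O\big((c/Q)^{1/4}\big)\qquad\text{for all }c\geqslant1.
\end{align}
\end{lem}

\begin{proof}
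By \eqref{2eq: rho}, a reduced fraction $a/c$ occurs as a frequency of $\rho_q$ only if $q=ck$ for some $k$. Its coefficient is then
\begin{align*}
\frac{S(ak,ak;ck)}{ck}=\frac{\varphi(ck)}{\varphi(c)}\cdot\frac{S(a,a;c)}{ck}.
\end{align*}
A comparison of Euler factors shows that, for $\mathrm{Re}(s)>1$,
\begin{align*}
\sum_{k\geqslant1}\frac{\varphi(ck)}{\varphi(c)k^{1+s}}=\frac{\zeta(s)}{\zeta(1+s)}\prod_{p\mid c}\big(1-p^{-1-s}\big)^{-1}.
\end{align*}
Let $\widehat\lambda_q(a/c)$ be the coefficient of $e(an/c)$ in the $q$-periodic function $\lambda_q(n)$; it vanishes unless $c\mid q$. By \eqref{2eq: Zagier},
\begin{align*}
\sum_q\frac{\widehat\lambda_q(a/c)}{q^s}=\frac{S(a,a;c)}{c^{1+s}}\frac{\zeta(2s)}{\zeta(1+s)}\prod_{p\mid c}\big(1-p^{-1-s}\big)^{-1}.
\end{align*}
So \eqref{4eq: Fourier} holds with
\begin{align*}
V(c)=\frac1{2\pi i}\int_{(1)}\widetilde v(z)\Big(\frac Qc\Big)^z\frac{\zeta(2+2z)}{\zeta(2+z)}\prod_{p\mid c}\big(1-p^{-2-z}\big)^{-1}\nd z.
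\end{align*}
On expanding the Dirichlet series, $V(c)$ becomes a real linear combination of the values $v(ck/Q)$, $k\geqslant1$. Hence it vanishes for $c>2Q$. Moving the contour to $\mathrm{Re}(z)=-1/4$ gives \eqref{4eq: V}, and boundedness follows.
\end{proof}

Insert \eqref{4eq: Fourier} into \eqref{3eq: beta Q} and apply the Poisson summation formula in $n$. The dual variable combines with $a$, and we obtain
\begin{align}\label{4eq: Poisson}
B(\tau)=\sum_{c\leqslant2Q}\frac{V(c)}{c^2}\sum_{\substack{a\in\BZ\\(a,c)=1}}S(a,a;c)\,I(a/c,\tau),
\end{align}
where
\begin{align*}
I(r,\tau)=\int_0^\infty G(2\log x)\,x^{-2i\tau}e(rx)\,\nd x.
\end{align*}

\subsection{Analysis of the Fourier Integral}

\begin{lem}\label{lem: integral}
If $r\leqslant0$ or $r>T$, then $I(r,\tau)\ll T^{-A}(1+|r|)^{-2}$. If $r>0$, then
\begin{align*}
I(r,\tau)=\epsilon(\tau)\sqrt{\frac\tau\pi}\,r^{2i\tau-1}\Big(G\Big(2\log\frac\tau{\pi r}\Big)+O\Big(\frac1T\Big)\Big),
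\end{align*}
where $\epsilon(\tau)=e^{2i\tau+\pi i/4}(\pi/\tau)^{2i\tau}$ has modulus $1$.
\end{lem}

\begin{proof}
Put $x=e^y$, so that the phase is $2\pi re^y-2\tau y$. On the support, $T^{3/4}\leqslant e^y\leqslant N$. If $r\leqslant0$ or $r>T$, the first derivative of the phase has size $\asymp T+|r|e^y$, and the higher derivatives are no larger. Repeated integration by parts gives the first claim.

For $r>0$ put instead $x=x_0e^y$, with $x_0=\tau/\pi r$. Then
\begin{align*}
I(r,\tau)=x_0^{1-2i\tau}\int G(2\log x_0+2y)\,e^y\exp\big(2i\tau(e^y-y)\big)\,\nd y.
\end{align*}
Split the integral by a smooth partition of unity into pieces supported on intervals of bounded length. The only stationary point is $y=0$, and by the stationary phase formula the piece around it equals
\begin{align*}
e^{2i\tau+\pi i/4}\sqrt{\pi/\tau}\,\big(G(2\log x_0)+O(1/\tau)\big).
\end{align*}
Any other piece, supported near $y$ say, is $O\big(e^y(\tau(1+e^y))^{-A}\big)$ by integration by parts. These add up to $O(\tau^{-A})$.
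\end{proof}

Let $\mathscr R$ be the set of reduced fractions $r=a/c$ with $0<r\leqslant T$ and $c\leqslant2Q$. For $r\in\mathscr R$ put
\begin{align}\label{4eq: alpha}
\alpha_r=\frac{S(a,a;c)V(c)}{ac}\ll\frac{d(c)}{a\sqrt c}.
\end{align}
Then $\sum_r|\alpha_r|\ll Q^{1/2}T^\vep$, so \eqref{4eq: Poisson} and Lemma \ref{lem: integral} yield
\begin{align}\label{4eq: dual}
B(\tau)=\epsilon(\tau)B^*(\tau)+O(T^\vep),\qquad B^*(\tau)=\sqrt{\frac\tau\pi}\sum_{r\in\mathscr R}\alpha_r\,r^{2i\tau}G\Big(2\log\frac\tau{\pi r}\Big).
\end{align}

\section{Proof of Proposition \ref{prop: main}}\label{sec: proof main}

Let $\mathscr M$ denote the main term in \eqref{1eq: main}. By \eqref{1eq: support}, only the pairs with
\begin{align}\label{5eq: ratio}
T^{-1/4}\ll c/a\ll T^{1/5}
\end{align}
contribute to it. For a given $c$, the sum of $a^{-2}$ over this range is $O(\min\{1,T^{1/5}/c\})$. Hence $\mathscr M\ll T^{2+\vep}$ by \eqref{2eq: Weil}. We shall prove that
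\begin{align}\label{5eq: goal}
4\int w\Big(\frac\tau T\Big)|B^*(\tau)|^2\nd\tau=\mathscr M+O\big(T^{2-\eta/2+\vep}\big).
\end{align}
Together with Lemma \ref{lem: truncation}, \eqref{4eq: dual}, and Cauchy--Schwarz, this gives \eqref{1eq: main} with the error term $O(T^{2-3\eta/8+\vep})$.

Open the square in \eqref{5eq: goal} to get a sum over $r,r'\in\mathscr R$.

\subsection{Contribution from the Diagonal}

The condition $r\leqslant T$ follows from \eqref{5eq: ratio}, and $V(c)=0$ for $c>2Q$. So the terms $r=r'$ give exactly $\mathscr M$, with $\varrho(c)$ replaced by $V(c)$. By \eqref{4eq: V}, the difference is
\begin{align*}
\ll T^2\sum_{c\geqslant1}\frac{d(c)^2}c\Big(\frac cQ\Big)^{1/4}\min\Big\{1,\frac{T^{1/5}}c\Big\}\ll T^{2+\vep}\Big(\frac{T^{1/5}}Q\Big)^{1/4}\ll T^{2-7/40+\vep}.
\end{align*}
This is acceptable, as $\eta/2\leqslant1/10$.

\subsection{Contribution from the Off-Diagonal}

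After two integrations by parts in $\tau$, the terms $r\neq r'$ are bounded by
\begin{align}\label{5eq: off}
T^2\sum_{r\neq r'}\frac{|\alpha_r\alpha_{r'}|}{(1+T|\log r-\log r'|)^2}.
\end{align}
For $r=a/c$ put $\delta_r=1/(4aQ)$. If $r'=a'/c'\neq r$, then $|r'/r-1|\geqslant1/(ac')\geqslant2\delta_r$. By symmetry,
\begin{align*}
|\log r-\log r'|\geqslant\max\{\delta_r,\delta_{r'}\}.
\end{align*}
Thus the open intervals of length $\delta_{r'}$ centered at the points $\log r'$ are disjoint. On the interval attached to $r'\neq r$ we have $|x-\log r|\leqslant\frac32|\log r'-\log r|$. Consequently, for each $r$,
\begin{align*}
\sum_{r'\neq r}\frac{\delta_{r'}}{(1+T|\log r-\log r'|)^2}\ll\int_{-\infty}^\infty\frac{\nd x}{(1+T|x|)^2}\ll\frac1T.
\end{align*}
Now use $2|\alpha_r\alpha_{r'}|\leqslant\alpha_r^2\delta_{r'}/\delta_r+\alpha_{r'}^2\delta_r/\delta_{r'}$. In view of \eqref{4eq: alpha}, the sum \eqref{5eq: off} is
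\begin{align*}
\ll T\sum_{r\in\mathscr R}\frac{\alpha_r^2}{\delta_r}\ll TQ\sum_{c\leqslant2Q}\sum_{a\leqslant Tc}\frac{d(c)^2}{ac}\ll QT^{1+\vep}=T^{2-\eta/2+\vep}.
\end{align*}
This proves \eqref{5eq: goal}, and hence Proposition \ref{prop: main}.

\section{Proof of Proposition \ref{prop: Kloosterman}}

\subsection{The Upper Bound}

It suffices to treat $x<c\leqslant2x$ with $x$ large. Put $z=x^{1/4}$ and $P_0=e^{64}$. Write $c=p_1^{e_1}p_2^{e_2}\cdots$ with $p_1<p_2<\cdots$. Let $c_1$ be the longest initial product $p_1^{e_1}\cdots p_i^{e_i}$ not exceeding $z$, and let $c_2=c/c_1$. Let $P$ be the least prime factor of $c_2$, with $P^e\,\|\,c_2$. Then $(c_1,c_2)=1$, every prime factor of $c_1$ is less than $P$, and $c_1P^e>z$. By \eqref{2eq: Weil},
\begin{align}\label{6eq: split}
f(a;c)\leqslant4^{\Omega(c_2)}f(a\overline{c_2};c_1),
\end{align}
where $\Omega$ counts prime factors with multiplicity. For $c_1\leqslant z$ coprime to $a$ and $2\leqslant y\leqslant z^{1/2}$, Lemma \ref{lem: sieve} gives
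\begin{align}\label{6eq: sieve}
\sum_{\substack{c_2\leqslant2x/c_1,\ (c_2,c_1)=1\\ p\mid c_2\,\Rightarrow\,p>y}}f(a\overline{c_2};c_1)\ll\frac{m(c_1)}{c_1}\cdot\frac{x}{\log y}.
\end{align}
There are four cases.

\smallskip
(1) \emph{$P>z^{1/2}$.} Here $\Omega(c_2)\leqslant8$. By \eqref{6eq: split}, \eqref{6eq: sieve} with $y=z^{1/2}$, and \eqref{2eq: sum of m}, the contribution is $O(x)$.

\smallskip
(2) \emph{$P\leqslant z^{1/2}$ and $c_1\leqslant z^{1/2}$.} Here $P^e>z^{1/2}$ and $e\geqslant2$, so $c$ has a square-full divisor greater than $z^{1/2}$. There are $O(xz^{-1/4})$ such $c$, and each has $f(a;c)\ll x^\vep$.

\smallskip
(3) \emph{$P\leqslant P_0$ and $c_1>z^{1/2}$.} The sum of $c_1^{-1/2}$ over all integers composed of primes below $P_0$ converges. So there are again $O(xz^{-1/4})$ such $c$.

\smallskip
(4) \emph{$P_0<P\leqslant z^{1/2}$ and $c_1>z^{1/2}$.} Let $k\geqslant2$ be the integer with $z^{1/(k+1)}<P\leqslant z^{1/k}$. Then $\Omega(c_2)\leqslant5(k+1)$. By \eqref{6eq: split} and \eqref{6eq: sieve} with $y=z^{1/(k+1)}$, a given $k$ contributes
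\begin{align}\label{6eq: k}
\ll4^{5k}k\,\frac{x}{\log z}\sum_{\substack{c_1>z^{1/2}\\ p\mid c_1\,\Rightarrow\,p\leqslant z^{1/k}}}\frac{m(c_1)}{c_1}.
\end{align}
Apply Rankin's trick with $\sigma=16k/\log z$. Since $z^{1/k}>P_0$, we have $\sigma\leqslant1/4$. For $p\leqslant z^{1/k}$ we have $\sigma\log p\leqslant16$, and so $p^\sigma=1+O(\sigma\log p)$. The sum in \eqref{6eq: k} is therefore at most
\begin{align*}
z^{-\sigma/2}\prod_{p\leqslant z^{1/k}}\big(1+p^{\sigma-1}+O(p^{-3/2})\big)\ll e^{-8k}\log z.
\end{align*}
As $4^5<e^8$, the sum of \eqref{6eq: k} over $k$ is $O(x)$.

\smallskip
None of the implied constants depends on $a$. This proves \eqref{1eq: upper}.

\subsection{The Lower Bound}

In this subsection the implied constants are absolute, and $x$ is large in terms of $\eta$. Let $\mathscr C$ be the set of integers $c=qp_1p_2p_3$ in $(x,(1+\eta)x]$ such that
\begin{align*}
q\leqslant x^{0.01}\text{ is square-free},\qquad x^{0.30}<p_1\leqslant x^{0.31},\qquad x^{0.32}<p_2\leqslant x^{0.33}.
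\end{align*}
Then $x^{0.35}<p_3\leqslant2x^{0.38}$, so the factorization is unique. Give $c$ the weight
\begin{align*}
\xi(c)=f(\overline{p_1p_2p_3};q).
\end{align*}
By \eqref{2eq: Weil},
\begin{align}\label{6eq: product}
f(1;c)=\xi(c)\prod_{i=1}^3f(\overline{c/p_i};p_i).
\end{align}

\begin{lem}\label{lem: total}
We have $\sum_{c\in\mathscr C}\xi(c)\gg\eta x$.
\end{lem}

\begin{proof}
Fix $p_1$ and $p_2$, and put $Y=x/(p_1p_2)$. Split $p_3$ into residue classes modulo $q$. The sum of $f(\,\cdot\,;q)$ over the reduced classes is $\varphi(q)m(q)\leqslant q$. Hence, for each $q$,
\begin{align*}
\sum_{p_3}\xi(c)=m(q)\int_{Y/q}^{(1+\eta)Y/q}\frac{\nd t}{\log t}+O\big(qE(2Y/q;q)\big).
\end{align*}
By \eqref{2eq: sum of m}, the main terms add up to $\gg\eta Y$. By \eqref{2eq: BV}, the error terms with $H\leqslant q<2H$ add up to
\begin{align*}
\ll H\sum_{q<2H}E(2Y/H;q)\ll\frac{Y}{\log^3x}.
\end{align*}
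There are $O(\log x)$ such dyadic ranges, so the sum over $q$ and $p_3$ is $\gg\eta Y$. It remains to note that $\sum1/(p_1p_2)\gg1$.
\end{proof}

For $\delta>0$, call $c\in\mathscr C$ \emph{bad} if $f(\overline{c/p};p)\leqslant\delta^2$ for some $p\in\{p_1,p_2,p_3\}$.

\begin{lem}\label{lem: bad}
If $x$ is large in terms of $\delta$, then $\sum_{c\ \mathrm{bad}}\xi(c)\ll\delta x$.
\end{lem}

\begin{proof}
Fix $q$ and the prime $p\in(x^{0.3},2x^{0.38}]$ that makes $c$ bad, and write $c=qpn$. Then $n\leqslant2x/(qp)$ is coprime to $qp$ and has no prime factor below $x^{0.3}$. Consider
\begin{align*}
F(n)=f(\overline{pn};q)\cdot\mathbf 1\big[f(\overline{qn};p)\leqslant\delta^2\big].
\end{align*}
This is a function on $(\BZ/qp\BZ)^\times$. By the Chinese remainder theorem and Lemma \ref{lem: Katz}, its mean value is at most $2\delta\,m(q)$. Since $2x/(qp)^2\geqslant x^{0.22}/2$, Lemma \ref{lem: sieve} applies to the modulus $qp$ with $y=x^{0.05}$. So the sum in question is
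\begin{align*}
\ll\frac{\delta x}{\log x}\sum_{q\leqslant x^{0.01}}\frac{m(q)}q\sum_{x^{0.3}<p\leqslant2x^{0.38}}\frac1p\ll\delta x.\qquad\qedhere
\end{align*}
\end{proof}

Take $\delta$ to be a sufficiently small constant multiple of $\eta$. By Lemmas \ref{lem: total} and \ref{lem: bad}, the $c\in\mathscr C$ that are not bad have total weight $\gg\eta x$. For these $c$, \eqref{6eq: product} gives $f(1;c)\geqslant\delta^6\xi(c)$. This proves \eqref{1eq: lower}.

\section{Proof of the Theorems}

\subsection{Proof of Theorem \ref{thm: form factor}}

By Plancherel and Weyl's law, the denominator in \eqref{1eq: K} is asymptotic to
\begin{align*}
2\pi\|g\|_2^2\sum_jw\Big(\frac{t_j}T\Big)\sim\frac\pi3\|g\|_2^2\int\tau w\Big(\frac\tau T\Big)\nd\tau.
\end{align*}
For $U$ in the range \eqref{1eq: range} and $T$ large, $G(u)=g(u-U)$ is $\eta$-admissible with $\eta=\min\{\vep/2,1/5\}$. We have $\widehat G(t)=e^{iUt}\widehat g(t)$. By Proposition \ref{prop: main}, the numerator in \eqref{1eq: K} equals
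\begin{align*}
\frac\pi3\|g\|_2^2\int\tau w\Big(\frac\tau T\Big)\kappa\Big(\frac{\pi e^{U/2}}\tau\Big)\nd\tau+O(T^{2-\eta/4}).
\end{align*}
Here $\pi e^{U/2}/\tau>1$. So both \eqref{1eq: asymptotic} and \eqref{1eq: plateau} follow once we show that
\begin{align}\label{7eq: kappa}
\kappa(y)\asymp_g1\qquad\text{for }y\geqslant1.
\end{align}

In \eqref{1eq: kappa} we have $c\asymp ay$ and $1\leqslant\varrho(c)\leqslant\zeta(2)$. By \eqref{1eq: upper}, each $a$ contributes $O(a^{-2})$, which gives the upper bound.

For large $y$, keep only the terms $a=1$. Since $g$ is bounded away from zero on some interval, \eqref{1eq: lower} gives $\kappa(y)\gg1$.

Finally, $S(a,a;p)\neq0$, because it is congruent to $-1$ modulo the prime $1-e(1/p)$ of $\BZ[e(1/p)]$. The fractions $p/a$ with $p\nmid a$ are dense in $(0,\infty)$. Hence $\kappa(y)>0$ for every $y$. Being a sum of non-negative continuous functions, $\kappa$ is lower semi-continuous, so it is bounded away from zero on compact sets. This proves \eqref{7eq: kappa}.

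\subsection{Proof of Theorem \ref{thm: Weyl}}

Let $\CL=\log T$ and $U=11\CL/5$, and choose $w\leqslant1$ supported in $[5/4,7/4]$. Fix a real even $k\in C_c^\infty(-1/10,1/10)$ with $k(0)=1$ and $\widehat k\geqslant0$. The kernel
\begin{align*}
P(t)=\frac1{2\pi}\int k(u/\CL)e^{itu}\,\nd u
\end{align*}
is non-negative, has integral $1$, and is $O(\CL(1+\CL|t|)^{-A})$. For $5T/4\leqslant\tau\leqslant7T/4+1$ put
\begin{align*}
W(\tau)=\int_0^\infty R(t)P(t-\tau)e^{iU(t-\tau)}\nd t,\qquad W_0(\tau)=\int_0^\infty R(t)P(t-\tau)\,\nd t.
\end{align*}
Since $R(t)\ll1+t^2$, the range $t\notin[T,2T]$ contributes $O(T^{-A})$ to these integrals and to the similar ones below.

The function
\begin{align*}
G(u)=\frac{\CL}u\,k\Big(\frac{u-U}{\CL}\Big)
\end{align*}
is $1/10$-admissible, and the derivative of $\widehat G(t)$ is $2\pi i\CL P(t)e^{iUt}$. By \eqref{1eq: Weyl}, \eqref{3eq: smooth part}, and integration by parts,
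\begin{align}\label{7eq: Z and W}
Z_G(\tau)=\int_0^\infty\widehat G(t-\tau)\,\nd R(t)+O(1)=-2\pi i\CL\,W(\tau)+O(1).
\end{align}

\smallskip
\emph{The mean square.} There is a constant $0<\theta<1/10$ such that $G\geqslant1/4$ on $J=[U-\theta\CL,U+\theta\CL]$. Let $J'\subset J$ be an interval of length $1$. The condition $2\log(c\tau/\pi)\in J'$ places $c$ in an interval $[x,\sqrt e\,x]$ with $x\geqslant T^{1/20}$. By \eqref{1eq: lower},
\begin{align}\label{7eq: unit}
\sum_{2\log(c\tau/\pi)\in J'}\frac{S(1,1;c)^2}{c^2}\gg1.
\end{align}
Now $J$ contains $\gg\CL$ disjoint intervals of length $1$. Keeping only the terms $a=1$ in Proposition \ref{prop: main}, we find that $\int w(\tau/T)|Z_G(\tau)|^2\nd\tau\gg T^2\CL$. By \eqref{7eq: Z and W},
\begin{align}\label{7eq: W}
\int w\Big(\frac\tau T\Big)|W(\tau)|^2\nd\tau\gg\frac{T^2}{\CL}.
\end{align}
By Cauchy--Schwarz, $|W(\tau)|^2\leqslant\int R(t)^2P(t-\tau)\nd t$. So the left-hand side of \eqref{7eq: W} is at most $\int_T^{2T}R(t)^2\nd t+O(1)$, and \eqref{1eq: mean square} follows.

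\smallskip
\emph{The number variance.} The function $G_\varDelta(u)=G(u)(e^{-i\varDelta u}-1)$ is also $1/10$-admissible, uniformly for $\varDelta\leqslant1$, and
\begin{align*}
Z_{G_\varDelta}(\tau)=Z_G(\tau+\varDelta)-Z_G(\tau).
\end{align*}
So \eqref{7eq: Z and W} remains true if $G$ is replaced by $G_\varDelta$ and $R(t)$ by $R(t+\varDelta)-R(t)$.

Put $\gamma=\theta\eta/10$. Cut $J$ into intervals of length $1$, and discard those containing a point $u$ for which $\varDelta u$ is within $\gamma$ of $2\pi\BZ$. As $\eta/\CL\leqslant\varDelta\leqslant1$ and $|J|=2\theta\CL$, the number discarded is at most
\begin{align*}
\Big(\frac{\varDelta|J|}{2\pi}+2\Big)\Big(\frac{2\gamma}{\varDelta}+2\Big)\leqslant\Big(\frac{\gamma+1}\pi+\frac15\Big)|J|+4\leqslant\frac35|J|+4.
\end{align*}
On the remaining $\gg\CL$ intervals we have $|G_\varDelta|\gg_\eta1$. Using \eqref{7eq: unit} on these intervals, the preceding argument gives \eqref{1eq: number variance}.

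\smallskip
\emph{Large values of both signs.} We first show that
\begin{align}\label{7eq: W0}
W_0(\tau)\ll T^{1/10}.
\end{align}
Apply Lemma \ref{lem: trace} with
\begin{align*}
\phi(u)=k\Big(\frac u{\CL}\Big)\frac{\sin\tau u}{\pi u},\qquad h(t)=\int_{-\tau}^{\tau}P(t-s)\,\nd s.
\end{align*}
The two sums over $n$ are supported on $n\ll T^{1/20}$, so they are $O(T^{1/10})$. The same bound holds for $h(i/2)=\int\phi(u)e^{-u/2}\nd u$. By \eqref{2eq: omega}, replacing $\omega$ by $M'$ costs $O(\CL)$. Hence $\int_0^\infty h\,\nd R\ll T^{1/10}$. As $h'(t)=P(t+\tau)-P(t-\tau)$, an integration by parts gives \eqref{7eq: W0}.

By \eqref{7eq: W}, some $\tau\in[5T/4,7T/4]$ has $|W(\tau)|\gg\sqrt{T/\CL}$. With $\alpha=\arg W(\tau)$,
\begin{align*}
\int_0^\infty R(t)P(t-\tau)\big(1\pm\cos(U(t-\tau)-\alpha)\big)\,\nd t=W_0(\tau)\pm|W(\tau)|.
\end{align*}
The kernel on the left is non-negative, and its integral over $\BR$ is $1$ because $k(\pm U/\CL)=0$. Together with \eqref{7eq: W0}, this proves \eqref{1eq: Omega}.

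\appendix

\section{Local Calculations for the Height of the Plateau}\label{app: local}

This appendix is not used in the proofs above. It shows that the constant in \eqref{1eq: kappa} agrees with the Poisson prediction.

\begin{lem}
Let $\kappa^*(y)$ be the function obtained from \eqref{1eq: kappa} on replacing $S(a,a;c)^2$ by $c\,m(c)$. Then $\kappa^*(y)\to1$ as $y\to\infty$.
\end{lem}

\begin{proof}
We claim that, for every prime $p$,
\begin{align}\label{Aeq: local}
\sum_{k\geqslant1}\frac{m(p^k)}{p^k}=\frac{p+1}{p^2}.
\end{align}
For odd $p$ and $k\geqslant2$, Sali\'e's evaluation (see \cite[Chapter 12]{IK}) gives $f(a;p^k)=2\pm2\cos(8\pi a/p^k)$, with a sign independent of $a$. So $m(p^k)=2$, and \eqref{Aeq: local} follows from \eqref{2eq: m(p)}.

For $p=2$, let $\nu_k$ be the number of solutions of $y+\overline y\equiv z+\overline z\pmod{2^k}$. By orthogonality, $m(2^k)=2^{1-k}(\nu_k-2\nu_{k-1})$ for $k\geqslant2$. The congruence says that $(y\overline z-1)(yz-1)\equiv0$. For $k\geqslant3$, the map $(y,z)\mapsto(y\overline z,yz)$ is four-to-one onto the pairs of odd classes that are congruent modulo $8$. It follows that $\nu_k=1,4,8,32$ for $k=1,2,3,4$, and that $\nu_k=2^{k+1}(k-4)$ for $k\geqslant5$. Hence $m(2^k)=1/2,1,0,2,0$ for $k=1,\dots,5$, and $m(2^k)=4$ for $k\geqslant6$. The sum in \eqref{Aeq: local} is then $3/4$, as claimed.

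By \eqref{Aeq: local}, for fixed $a$ the multiplicative function $m(c)\varrho(c)^2\mathbf 1[(c,a)=1]$ has mean value
\begin{align*}
\mu_a=\prod_{p\mid a}\Big(1-\frac1p\Big)\prod_{p\nmid a}\Big(1-\frac1p\Big)\Big(1+\varrho(p)^2\frac{p+1}{p^2}\Big).
\end{align*}
Partial summation and dominated convergence now give
\begin{align*}
\lim_{y\to\infty}\kappa^*(y)=\frac6{\pi^2}\sum_{a\geqslant1}\frac{\mu_a}{a^2}=\frac6{\pi^2}\prod_p\Big(1-\frac1p\Big)\Big(\varrho(p)+\varrho(p)^2\frac{p+1}{p^2}\Big).
\end{align*}
The factor at $p$ simplifies to $\varrho(p)$, so the product is $\zeta(2)$.
\end{proof}

\end{document}
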